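\documentclass[11pt]{article}

\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\act}{\curvearrowright}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}

\title{Smoothness of orbit equivalences\\ for rigid actions on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the orbits of a rigid, strongly ergodic affine action determine its smooth structure. More generally, let a countable group act smoothly on a manifold $M$, preserving a volume. Assume that the action is strongly ergodic and has no invariant probability measure on $\PP(TM)$ above the volume. Then every stable orbit equivalence from any other volume preserving smooth action agrees, on each piece of a countable measurable partition, with a $C^\infty$ diffeomorphism. As an application, we classify up to stable orbit equivalence the actions of countable Zariski dense subgroups of a semisimple Lie group $G$ on the spaces $G/\Lambda$, with no assumption on the rank. For instance, the II$_1$ factor of a non-elementary Fuchsian group acting on $\mathrm{PSL}_2(\R)/\Lambda$ determines the hyperbolic surface $\mathbb{H}^2/\Lambda$ up to isometry.
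\end{abstract}

\section{Introduction}

A \emph{stable orbit equivalence} between two measure preserving actions of countable groups is a measure class preserving Borel bijection between subsets of positive measure, under which two points lie in the same orbit exactly when their images do. All free ergodic probability measure preserving actions of infinite amenable groups are orbit equivalent \cite{OW}. When such a group acts on a manifold, the orbits therefore retain nothing of the geometry, not even the dimension.

Higher rank lattices behave in the opposite way. Starting from Zimmer's cocycle superrigidity \cite{Zim}, Furman \cite{Fur1,Fur2} described the orbit equivalences of their standard actions on homogeneous spaces. Ioana \cite{Ioa} later classified strongly ergodic translation actions of dense subgroups of simply connected groups. These are isometric actions.

Popa \cite{Pop} found a source of rigidity which is available even for free groups. A probability measure preserving action $\Gamma\act X$ is \emph{rigid}, or has \emph{property (T) relative to the space}, if the inclusion $L^\infty(X)\subset L^\infty(X)\rtimes\Gamma$ has relative property (T). After work of Burger \cite{Bur} and of Ioana and Shalom \cite{IS}, the rigid affine actions were characterized by Bouljihad.

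\begin{thm}[\cite{Bou}]\label{bou}
Let $\Lambda$ be a lattice in a real Lie group $G$ with Lie algebra $\g$. The action of a countable group $\Gamma$ of affine transformations of $G/\Lambda$ is rigid if and only if $\Gamma$ preserves no probability measure on $\PP(\g)$.
\end{thm}

Rigidity is used to show that orbit equivalences are scarce. The orbit relation of a free ergodic rigid action has a countable outer automorphism group \cite[Theorem 4.4]{Pop}, and a counting argument of the same kind gives uncountably many orbit inequivalent actions of free groups \cite{GP}. These arguments do not say what the orbit equivalences are. We prove that, in the presence of strong ergodicity, the condition in Theorem \ref{bou} forces them to be smooth. The result is general in three respects:
\begin{itemize}
\item the actions need not be homogeneous, and the groups may be free;
\item all dynamical hypotheses concern one of the two actions only;
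\item the orbit equivalence is merely measurable, and its cocycle need not be integrable.
\end{itemize}

Let us fix the terminology. A \emph{smooth action} is an action of a countable group by $C^\infty$ diffeomorphisms of a manifold, not necessarily compact, which preserves a probability measure $\mu$ with smooth positive density. An action of $\Gamma$ is \emph{strongly ergodic} if $\mu(A_n)(1-\mu(A_n))\to0$ whenever $\mu(\gamma A_n\triangle A_n)\to0$ for all $\gamma\in\Gamma$. A Borel map from a subset of a manifold to a manifold is \emph{piecewise smooth} if its domain is, up to a null set, a countable union of Borel sets on each of which it agrees with a $C^\infty$ map defined on an open set. If these $C^\infty$ maps can be chosen to be diffeomorphisms between open sets, we speak of a \emph{piecewise diffeomorphism}. Two smooth maps which agree on a set have the same derivatives at its density points. Hence a piecewise smooth map has derivatives of all orders, well defined almost everywhere.

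\begin{thm}\label{main}
Let $\Gamma\act(M,\mu)$ be a smooth action such that
\begin{enumerate}[(i)]
\item no $\Gamma$-invariant probability measure on $\PP(TM)$ projects to $\mu$;
\item the action is strongly ergodic.
\end{enumerate}
Let $\Sigma\act N$ be any smooth action. Then every stable orbit equivalence $\theta$ from $\Sigma\act N$ to $\Gamma\act M$ is a piecewise diffeomorphism. In particular $\dim N=\dim M$, and $D\theta$ intertwines the two derivative cocycles.
\end{thm}

The word ``piecewise'' cannot be removed, since $\theta$ may be composed with any measurable bijection which preserves each orbit. For affine actions, Theorem \ref{bou} gives the following.

\begin{cor}
Every stable orbit equivalence from a smooth action to a rigid, strongly ergodic affine action on $G/\Lambda$ is a piecewise diffeomorphism.
\end{cor}

Rigid ergodic actions need not be strongly ergodic \cite{IV}, and we do not know whether (ii) can be weakened to ergodicity. However, an ergodic action satisfies (ii) as soon as the analogue of (i) holds for $T^*M$ (Lemma \ref{cotangent}). So ergodicity and (i) suffice on surfaces, and whenever a symplectic form or a pseudo-Riemannian metric is preserved. Every closed connected manifold of dimension at least $2$ carries examples: take a countable $C^1$-dense group of volume preserving diffeomorphisms. The theorem also shows that the orbit relation of $\mathrm{SL}_2(\Z)\act\mathbb{T}^2$ does not come from a smooth action in any dimension other than $2$.

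\smallskip

For translation actions on quotients of semisimple groups, smoothness leads to a complete classification. Given subgroups $\Gamma,\Lambda$ of $G$, we let $\Gamma\times\Lambda$ act on $G$ by $(\gamma,\lambda)g=\gamma g\lambda^{-1}$.

\begin{thm}\label{semisimple}
Let $G,G'$ be non-trivial connected semisimple Lie groups with trivial centre and no compact factor. Let $\Lambda<G$, $\Lambda'<G'$ be lattices and let $\Gamma<G$, $\Gamma'<G'$ be countable Zariski dense subgroups. Let $\theta$ be a stable orbit equivalence from $\Gamma\act G/\Lambda$ to $\Gamma'\act G'/\Lambda'$.

Then there are a decomposition $G=G_1\times G_2$, an isomorphism $\tau:G\to G'$ and $b\in G'$ such that the map
\[\Theta:G\to G',\qquad \Theta(g_1g_2)=\tau(g_1g_2^{-1})\,b,\]
conjugates $\Gamma\times\Lambda$ onto $\Gamma'\times\Lambda'$, and $\theta(g\Lambda)\in\Gamma'\Theta(g)\Lambda'$ almost everywhere.

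In particular, when $G$ is simple, the two actions are stably orbit equivalent if and only if some isomorphism $\tau:G\to G'$ satisfies one of the following:
\begin{enumerate}[(a)]
\item $\tau(\Gamma)=\Gamma'$ and $\tau(\Lambda)$ is conjugate to $\Lambda'$;
\item $\tau(\Lambda)=\Gamma'$ and $\tau(\Gamma)$ is conjugate to $\Lambda'$.
\end{enumerate}
\end{thm}

For lattices $\Gamma$ in simple groups of higher rank, results of this form, including the exchange (b), are due to Furman \cite{Fur1,Fur2}. Here $G$ may be $\mathrm{PSL}_2(\R)$, and $\Gamma$ may be dense, or discrete of infinite covolume. The uniqueness of Cartan subalgebras proved by Popa and Vaes \cite{PV} turns this into a statement about factors.

\begin{cor}\label{factors}
In Theorem \ref{semisimple}, let $G$ be simple of real rank one and let $\Gamma$ be discrete. Then $L^\infty(G/\Lambda)\rtimes\Gamma$ has trivial fundamental group, and it is stably isomorphic to $L^\infty(G'/\Lambda')\rtimes\Gamma'$ if and only if (a) or (b) holds. In particular, for a fixed non-elementary Fuchsian group $\Gamma$, the factor $L^\infty(\mathrm{PSL}_2(\R)/\Lambda)\rtimes\Gamma$ determines $\mathbb{H}^2/\Lambda$ up to isometry.
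\end{cor}

Theorem \ref{main} has a relative in smooth dynamics. Gorodnik, Hitchman and Spatzier \cite{GHS} proved the smoothness of \emph{topological conjugacies} between certain affine actions of Zariski dense groups and their $C^1$-small perturbations. An orbit equivalence is harder to handle, because its cocycle agrees at two nearby points only for a short time and only with high probability. Our proof is an induction on scales in the manner of Campanato \cite{Cam}. Suppose that $\theta$ is close to polynomials on small balls, outside a set of small measure. A bounded number of steps of a random walk improves the approximation of certain components of $\theta$ along certain subspaces. An identity between difference operators, which plays the role of Journ\'e's lemma \cite{Jou}, combines these partial gains. The exceptional set grows in the process, and strong ergodicity is used to shrink it again.

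\medskip

Section 2 collects the tools. Theorem \ref{main} is proved in Section 3, and Section 4 deals with semisimple groups.

\section{Preliminary lemmas}

In this section $V$ and $W$ are Euclidean spaces of dimensions $d,d'\geq1$, and $|A|$ is the Lebesgue measure of $A\subset V$. We fix a bounded Borel set $X\subset V$ with $|X|=1$ and an ergodic countable Borel equivalence relation $\cR$ on $X$ which preserves Lebesgue measure. Its full group is denoted by $[\cR]$.

For a cocycle $\beta:\cR\to\mathrm{GL}(W)$ and $\gamma\in[\cR]$, we write $\beta(\gamma,x)$ for the value of $\beta$ at $(\gamma x,x)$. An \emph{invariant field} for $\beta$ is a measurable family $(m_x)_{x\in X}$ of probability measures on $\PP(W)$ with $m_{\gamma x}=\beta(\gamma,x)_*m_x$ almost everywhere, for all $\gamma\in[\cR]$.

The first lemma is the only place where hypothesis (i) enters. It is a variation on Furstenberg and Kifer \cite{FK}, and it uses the following theorem of Ledrappier \cite{Led}. Let $c$ be a log-integrable cocycle of invertible matrices over a probability preserving map $T$, not necessarily invertible. If all Lyapunov exponents of $c$ are equal, then every invariant lift of the measure to the projective bundle has conditional measures satisfying $m_{Tz}=c(z)_*m_z$.

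\begin{lem}\label{kits}
Let $\alpha:\cR\to\mathrm{GL}(V)$ and $\beta:\cR\to\mathrm{GL}(W)$ be cocycles, and assume that $\beta$ has no invariant field. There is $\chi>0$ with the following property. For all $\delta,\varepsilon>0$ there is $A\geq1$ such that, for every large enough $n$, one can find
\begin{itemize}
\item elements $\gamma_i\in[\cR]$, for $1\leq i\leq d+d'-1$,
\item finitely many disjoint Borel sets $Y\subset X$ of total measure $>1-\delta$,
\item for each of these sets $Y$, subspaces $E_i\subset V$ and $F_i\subset W^*$,
\end{itemize}
satisfying:
\begin{enumerate}[(a)]
\item $\|\alpha(\gamma_i,y)v\|\leq e^{\varepsilon n}\|v\|$ for $y\in Y$ and $v\in E_i$;
\item $\|\ell\circ\beta(\gamma_i,y)^{-1}\|\leq e^{-\chi n}\|\ell\|$ for $y\in Y$ and $\ell\in F_i$;
\item for every set $J$ of $d$ indices, each $v\in V$ is a sum of vectors $v_j\in E_j$, $j\in J$, of norm at most $A\|v\|$; the same holds in $W^*$ for the $F_i$ and every set of $d'$ indices.
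\end{enumerate}
\end{lem}

\begin{proof}
The relation $\cR$ is generated by countably many involutions \cite{FM}. Cutting them into pieces, we obtain a countable group $\Gamma_0\subset[\cR]$ generating $\cR$ such that $\alpha(\gamma,\cdot)^{\pm1}$ and $\beta(\gamma,\cdot)^{\pm1}$ are bounded for each $\gamma\in\Gamma_0$. Choose a symmetric probability measure $\kappa$ of full support on $\Gamma_0$ which makes both cocycles log-integrable. Give $\Omega=\Gamma_0^{\N}$ the measure $\mathbf P=\kappa^{\N}$ and put $g_n(\omega)=\omega_n\cdots\omega_1$. The map
\[T(\omega,x)=((\omega_2,\omega_3,\dots),\omega_1x)\]
is ergodic on $\Omega\times X$, and Oseledets' theorem applies. We treat two cases together:
\begin{enumerate}[(1)]
\item $c$ is the dual cocycle of $\alpha$, and $S(\omega,x)\subset V^*$ is the space of vectors of exponent $<0$;
\item $c=\beta$, and $S(\omega,x)\subset W$ is the space of vectors of exponent $\leq0$.
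\end{enumerate}

Let $Z(x)$ be the space of vectors which lie in $S(\omega,x)$ for almost every $\omega$. Then $c(\gamma,x)Z(x)=Z(\gamma x)$ for $\gamma\in\Gamma_0$. We claim that $Z=0$. Otherwise, consider the restriction of $c$ to $Z$. The logarithm of the modulus of its determinant changes sign under $(\gamma,x)\mapsto(\gamma^{-1},\gamma x)$, so its exponents have sum zero. This is impossible in case (1). In case (2), all exponents on $Z$ vanish. By averaging, there is a $\kappa$-stationary probability measure $m=\int m_x\,dx$ on the bundle $\PP(Z)$. Ledrappier's theorem, applied to $\mathbf P\times m$, shows that $(m_x)$ is an invariant field, against our assumption. So $Z=0$.

For $z\neq0$ put $p(x,z)=\mathbf P\{\omega:z\in S(\omega,x)\}$. This function is upper semicontinuous in $z$ and depends only on the line through $z$. Since $Z=0$, its maximum $\bar p(x)$ is less than $1$. Now
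\[p\big(g_nx,c(g_n,x)z\big)=\mathbf P\big(z\in S(\omega,x)\mid\omega_1,\dots,\omega_n\big)\]
tends to $1$ almost surely on the event $z\in S(\omega,x)$. On the other hand $\liminf\bar p(g_nx)<1$ almost surely, by recurrence. Hence, for almost every $x$, we have $p(x,z)=0$ for all $z\neq0$.

Let $E(\omega,x)\subset V$ and $F(\omega,x)\subset W^*$ be the annihilators of $S(\omega,x)$ in cases (1) and (2). The exponents of $\alpha$ on $E$ are $\leq0$. Those of the dual cocycle of $\beta$ on $F$ are $<-\chi$, for some $\chi>0$. We have just seen that a given proper subspace of $V$ almost surely does not contain $E(\omega,x)$, and similarly for $F$. So $d$ independent copies of $E$ span $V$, and $d'$ independent copies of $F$ span $W^*$.

By Fubini's theorem we can fix paths $\omega^1,\dots,\omega^{d+d'-1}$ such that these growth and spanning properties hold for almost every $x$. Choose $A$ so that (c) holds with constant $A/2$ on a set of measure $>1-\delta/2$. For large $n$ and $\gamma_i=g_n(\omega^i)$, the inequalities (a) and (b) are strict for unit vectors on a set of measure $>1-\delta/2$. At a point of both sets, (a), (b) and (c) survive a small perturbation of the subspaces. We may thus take the subspaces in a countable dense family, and keep finitely many of the resulting level sets $Y$.
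\end{proof}

Write $\Delta_v\varphi(y)=\varphi(y+v)-\varphi(y)$. We need two classical facts about the unit ball $B\subset V$.
\begin{itemize}
\item \emph{Whitney's inequality} \cite{Bru}. If $g$ is a bounded Borel function on $B$ and $|\Delta_v^qg(a)|\leq1$ whenever $a,a+qv\in B$, then $g$ is almost everywhere within $C(d,q)$ of a polynomial of degree $<q$. (The Borel case follows from the continuous case by mollification.)
\item \emph{Remez' inequality} \cite{BG}. If a polynomial of degree $<q$ is bounded by $1$ on a subset of $B$ of relative measure $\geq\delta$, then it is bounded on $B$ by $C(d,q,\delta)$, and so are its derivatives.
\end{itemize}
The next lemma is a version of Whitney's inequality which allows an exceptional set. The proof is the self-correction argument of Rubinfeld and Sudan \cite{RS}.

\begin{lem}\label{diff}
For $q\geq1$ there are constants $R,C\geq1$, depending only on $d,d',q$, with the following property. Let $\varphi:V\to W$ be Borel and let $s,t,\delta>0$. Assume that
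\[\big|\{y:\|\Delta_{sv}^q\varphi(y)\|>t\}\big|\leq\delta\qquad\text{whenever }\|v\|\leq R.\]
Then there is a set $Z$ with $|Z|\leq C\delta$ such that, on every ball of radius $s$, the map $\varphi$ is within $Ct$ of a polynomial of degree $<q$ outside $Z$.
\end{lem}

\begin{proof}
We may assume that $W=\R$, $t=1$ and $s=1/2$. Put $R_0=(q+2)^2$ and $R=2R_0$. Call a pair $(a,v)$ \emph{bad} if $|\Delta_v^q\varphi(a)|>1$. We prove the following local statement: if the bad pairs in $R_0B\times R_0B$ have measure $\eta$, then $\varphi$ is within $O(1)$ of a polynomial of degree $<q$ on $B$, outside a set of measure $O(\eta)$. The lemma follows by applying it to the unit balls centred on a maximal $1/2$-separated set. We may assume that $\eta$ is small.

Put $c_j=(-1)^{j+1}\binom qj$ and $T_v\varphi(a)=\sum_{j=1}^qc_j\varphi(a+jv)$, so that $|T_v\varphi-\varphi|=|\Delta_v^q\varphi|$. Let $w,w',w''$ be independent and uniformly distributed in $B$. For $a\in B$, let $g(a)$ be the smallest median of $T_w\varphi(a)$. The function $g$ is Borel. It is bounded, because $\varphi$ is bounded on $R_0B$ outside a set of arbitrarily small measure. Moreover $|g(a)-\varphi(a)|\leq1$ unless $(a,w)$ is bad with probability at least $1/2$, and this happens on a set of measure $O(\eta)$.

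Fix $a\in B$ and $0\leq i\leq q$, and put $z=w+iw'$. For $1\leq j\leq q$, the pairs $(a+jz,w'')$ and $(a+jw'',z)$ have bounded densities. With probability $1-O(\eta)$ none of them is bad. In that case $T_z\varphi(a)$ and $T_{w''}\varphi(a)$ are both within $O(1)$ of $T_zT_{w''}\varphi(a)$. Since $z$ and $w''$ are independent, we get
\[T_{w+iw'}\varphi(a)=g(a)+O(1)\quad\text{with probability }1-O(\eta).\]
Now let $a,a+qv\in B$. We have
\[\sum_{i=0}^qc_i\,T_{w+iw'}\varphi(a+iv)=\pm\sum_{j=1}^qc_j\,\Delta^q_{v+jw'}\varphi(a+jw).\]
With probability $1-O(\eta)>0$, the left side is $\pm\Delta_v^qg(a)+O(1)$ and the right side is $O(1)$. Hence $\Delta_v^qg(a)=O(1)$, and Whitney's inequality applies to $g$.
\end{proof}

We now describe the maps whose regularity is at stake. Let $\cD(V)$ be the group of $C^\infty$ diffeomorphisms $f$ of $V$ such that all derivatives of positive order of $f$ and $f^{-1}$ are bounded. Every germ of a diffeomorphism of $V$ is the germ of an element of $\cD(V)$.

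\begin{defi}
A bounded Borel map $\varphi:X\to W$ is \emph{compatible} with $\cR$ if, for every $\gamma\in[\cR]$, almost all of $X$ splits into countably many Borel sets on each of which
\[\gamma x=f(x)\quad\text{and}\quad\varphi(\gamma x)=h(\varphi(x))\]
for some pair $(f,h)\in\cD(V)\times\cD(W)$. We call $(f,h)$ the \emph{label} of $\gamma$ on that set.
\end{defi}

Fix a compatible map $\varphi$ and an integer $m\geq1$.

\begin{defi}
A Borel set $H\subset X$ is \emph{$(r,u)$-flat} (of order $m$) if for every $x\in V$ there is a polynomial $Q:V\to W$ of degree $<m$ such that $\|D^iQ(0)\|\leq u^i$ for $1\leq i<m$ and
\[\|\varphi(x+ra)-Q(a)\|\leq u^m\qquad\text{whenever }a\in B\text{ and }x+ra\in H.\]
\end{defi}

Flatness is preserved when $H$ or $r$ decreases and when $u$ increases. The bounds on $D^iQ$ are chosen to suit the chain rule. Indeed, let $r\leq u\leq1$ and $h\in\cD(W)$, and let $\psi$ be a smooth map with $D^i\psi=O(r^{i-1})$ for $i\geq1$. On $B$ we have $D^jQ=O(u^j)$ for all $j\geq1$. So at every point where $\psi$ takes a value in $B$, the derivative $D^i(Q\circ\psi)$ is a sum of terms of size $O(u^jr^{i-j})$, and consequently
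\begin{equation}\label{chain}
D^i(h^{-1}\circ Q\circ\psi)=O(u^i)\qquad(i\geq1).
\end{equation}

\begin{lem}\label{pull}
For $(f,h)\in\cD(V)\times\cD(W)$ there is $C\geq1$ with the following property. Let $H$ be $(r,u)$-flat, where $r\leq u\leq1$ if $m\geq2$. Then the set
\[\{x\in X: f(x)\in H\text{ and }\varphi(f(x))=h(\varphi(x))\}\]
is $(r/C,Cu)$-flat.
\end{lem}

\begin{proof}
Let $C_0\geq1$ be a Lipschitz constant for $f$. Given $x\in V$, put $\psi(a)=(f(x+ra/C_0)-f(x))/r$, and let $Q$ be the polynomial given by the flatness of $H$ at $f(x)$. If $a\in B$ and $x+ra/C_0$ lies in our set, then
\[\varphi(x+ra/C_0)=h^{-1}(Q(\psi(a)))+O(u^m).\]
For $m=1$ the main term is constant. For $m\geq2$, replace it by its Taylor polynomial of degree $m-1$ and use \eqref{chain}.
\end{proof}

The following lemma enlarges flat sets. Let $k-1$ be the dimension of the space of polynomials $V\to W$ of degree $<m$, and put
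\[\delta_0=\frac1{6k}.\]
It will matter that the set $K$ below does not depend on $H$ or on the scale.

\begin{lem}\label{spread}
Assume that $\cR$ is strongly ergodic. For every $\delta>0$ there are a Borel set $K\subset X$ with $|K|\geq1-\delta$ and constants $C\geq1$, $r_1>0$ with the following property. Let $t\in\N$ and $r\leq r_1$, and let $H$ be an $(r,u)$-flat set with $|H|\geq1-\delta_0$. If $m\geq2$, assume that $r\leq u\leq C^{-t}$. Then $K$ becomes $(C^{-t}r,C^tu)$-flat after removal of a set of measure at most $2^{-t}$.
\end{lem}

\begin{proof}
By a theorem of Houdayer, Marrakchi and Verraedt \cite{HMV}, strong ergodicity implies that some finite subset of $[\cR]$ has a spectral gap on the space $L^2_0(X)$ of functions with mean zero. Taking a power of the associated lazy symmetric random walk, we get a finite family $S$ in $[\cR]$ whose averaging operator $P$ has norm at most $1/(9k)$ on $L^2_0(X)$. For $Z\subset X$ put
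\[Z^*=\{x\in X:P\mathbf 1_Z(x)>1/(3k)\}.\]
If $|Z|\leq\delta_0$, then Chebyshev's inequality gives $|Z^*|\leq(6k)^2(9k)^{-2}|Z|\leq|Z|/2$.

For each $\gamma\in S$, choose finitely many disjoint compact sets on each of which $\gamma$ has a single label. Do this so that the set $Z_0$ of points left uncovered for some $\gamma$ has measure at most $\min(\delta,\delta_0)/2$. Let $r_1$ be so small that a ball of radius $r_1$ meets at most one of the compact sets attached to each $\gamma$. Let $C$ be a constant for which Lemma \ref{pull} holds for all these labels.

Define $Z_{n+1}=Z_0\cup Z_n^*$. These sets increase and have measure at most $2|Z_0|$. Their union $Z_\infty$ contains $Z_\infty^*$. Put $K=X\setminus Z_\infty$.

Given $H$, let $U_0=X\setminus H$ and $U_{j+1}=U_j^*$, so that $|U_j|\leq2^{-j}$. We show by induction on $j\leq t$ that $K\setminus U_j$ is $(C^{-j}r,C^ju)$-flat. This is clear for $j=0$. Assume it for some $j<t$, and fix a ball of radius $C^{-j-1}r$. Take any $k$ points of $K\setminus U_{j+1}$ in this ball. The proportion of elements of $S$ sending one of them into $Z_\infty\cup U_j$ is at most $2/3$. So some $\gamma\in S$ sends all of them into $K\setminus U_j$, and it has the same label at all of them. By Lemma \ref{pull}, one polynomial satisfies the conditions of $(C^{-j-1}r,C^{j+1}u)$-flatness at these $k$ points.

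The conditions at a single point define a compact convex set of polynomials, in a space of dimension $k-1$. By Helly's theorem, one polynomial works for all points of $K\setminus U_{j+1}$ in the ball.
\end{proof}

We end with the criterion for strong ergodicity mentioned in the introduction. On closed manifolds, DeWitt and Dolgopyat \cite{DD} obtain spectral estimates from a closely related hypothesis.

\begin{lem}\label{cotangent}
Let $\Gamma\act(M,\mu)$ be an ergodic smooth action. If no invariant probability measure on $\PP(T^*M)$ projects to $\mu$, then the action is strongly ergodic.
\end{lem}

\begin{proof}
Suppose that $(A_n)$ is asymptotically invariant and $\mu(A_n)\to c\in(0,1)$. Put $f_n=\mathbf 1_{A_n}-c$. By ergodicity, $f_n\to0$ and $f_n^2\to c(1-c)$ weakly. A subsequence has a microlocal defect measure \cite{Ger}. This is a positive measure $\nu$ on the cosphere bundle such that $\langle Pf_n,f_n\rangle\to\int\sigma_P\,d\nu$ for every compactly supported classical pseudodifferential operator $P$ of order $0$, where $\sigma_P$ is the principal symbol.

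Multiplication operators show that $\nu$ projects to $c(1-c)\mu$. Conjugating $P$ by $\gamma\in\Gamma$ composes $\sigma_P$ with the cotangent action of $\gamma$, and it does not change the limit. So $\nu$ is invariant, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

\textbf{Reduction to charts.} Cover the domain of $\theta$ by countably many sets $X$ such that $X$ and $\theta(X)$ are relatively compact in charts of $N$ and $M$. It suffices to treat one such set, of positive measure. We may choose the chart of $N$ so that the volume is a multiple of Lebesgue measure and $|X|=1$. Thus $X\subset V$, and $\theta:X\to W$ is bounded and injective, where $d=\dim N$ and $d'=\dim M$. We extend $\theta$ by $0$ outside $X$.

Let $\cR$ be the restriction to $X$ of the orbit relation of $\Sigma$. It is strongly ergodic, since this property is invariant under stable orbit equivalence. The map $\theta$ is compatible with $\cR$, with labels given locally by elements of $\Sigma$ and $\Gamma$. If $\gamma$ has label $(f,h)$ at $x$, put
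\[\alpha(\gamma,x)=Df(x),\qquad\beta(\gamma,x)=Dh(\theta(x)).\]
These are well defined cocycles on $\cR$, because the derivative of a diffeomorphism is the identity almost everywhere on its fixed point set. An invariant field for $\beta$ would extend by equivariance from $\theta(X)$ to almost all of $M$, contradicting (i). So Lemma \ref{kits} applies.

\medskip

\textbf{Passing to a smaller scale.} From now on flatness refers to $\varphi=\theta$.

\begin{prop}\label{step}
Let $m\geq2$. There are $\delta\in(0,\delta_0]$ and $\rho,u_0\in(0,1)$ with the following property. If $r\leq u\leq u_0$ and there is an $(r,u)$-flat set of measure $\geq1-\delta$, then there is a $(\rho^4r,\rho u)$-flat set of measure $\geq1-\delta$.
\end{prop}

\begin{proof}
Put $p=m+1$ and $q=dd'p$, and let $R$ be given by Lemma \ref{diff}. We choose $\delta$ first, then a large integer $n$, and $u_0$ last. Constants written $C_1$ depend only on $d,d',m$ and $X$. Constants written $C_2$ may depend on $\delta$ and on the actions, but not on $n$, $r$ or $u$. Both may change from line to line. The constants implicit in $O(\cdot)$ may also depend on $n$.

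Apply Lemma \ref{kits} with $\varepsilon=\chi/(4m)$ and put $\rho=e^{-2\varepsilon n}$. Then
\[e^{\varepsilon n}=\rho^{-1/2},\qquad e^{-\chi n}=\rho^{2m},\]
and $A$ does not depend on $n$. Refining the sets $Y$, we may assume that each $\gamma_i$ has a single label on each of them. Let $H$ be $(r,u)$-flat with $|H|\geq1-\delta$, and put $s=\rho r$.

\smallskip

\emph{Step 1: differences along $E_i$.} Fix $Y$ and $i$. Let $w_1,\dots,w_p\in E_i$ have norm at most $AR$. Suppose that the $2^p$ points $y+s\sum_{l\in L}w_l$, for $L\subset\{1,\dots,p\}$, all lie in $Y\cap\gamma_i^{-1}H$. We claim that
\begin{equation}\label{directional}
\big|\ell\big(\Delta_{sw_1}\cdots\Delta_{sw_p}\theta(y)\big)\big|\leq2^{p+1}\rho^{2m}u^m\|\ell\|\qquad(\ell\in F_i).
\end{equation}
Let $(f,h)$ be the label of $\gamma_i$ on $Y$, and put $\psi(a)=(f(y+sa)-f(y))/r$. On the parallelepiped $\Pi$ spanned by the $w_l$, Lemma \ref{kits}(a) gives
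\[\|\psi\|\leq pAR\rho^{1/2}+O(r)\leq1,\]
provided $n$ is large and $u_0$ is small. Let $Q$ be the polynomial given by the flatness of $H$ at $f(y)$, and put $\Psi=h^{-1}\circ Q\circ\psi$. By \eqref{chain}, $D^p\Psi=O(u^{m+1})$ on $\Pi$. Hence
\[\Delta_{w_1}\cdots\Delta_{w_p}\Psi(0)=O(u^{m+1}).\]
Let $y'=y+sa$ be one of our $2^p$ points. Then $h(\theta(y'))=\theta(f(y'))=Q(\psi(a))+z$ with $\|z\|\leq u^m$. Therefore
\[\Psi(a)=h^{-1}\big(h(\theta(y'))-z\big)=\theta(y')-\beta(\gamma_i,y')^{-1}z+O(u^{2m}).\]
By Lemma \ref{kits}(b), the left side of \eqref{directional} is at most $(2^p\rho^{2m}u^m+O(u^{m+1}))\|\ell\|$. This proves the claim for small $u_0$.

\smallskip

\emph{Step 2: differences in all directions.} Fix $Y$ and a vector $v$ with $\|v\|\leq R$. For a set $J$ of $d$ indices, write $v=\sum_{j\in J}v_j$ as in Lemma \ref{kits}(c). By telescoping, $\Delta_{sv}$ is a sum of $d$ operators, each of which is some $\Delta_{sv_j}$ composed with a translation. So $\Delta_{sv}^{dp}$ is a sum of $d^{dp}$ translated products of $dp$ differences. In each product some index $j\in J$ occurs at least $p$ times. Select such an index.

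We expand the $d'$ factors of $\Delta_{sv}^q=(\Delta_{sv}^{dp})^{d'}$ in this way, one after the other. In each term we use, for the next factor, a set $J$ which avoids the indices already selected in that term. This is possible because there are $d+d'-1$ indices. In the end $\Delta_{sv}^q$ is a sum of $d^q$ operators $\mathsf D$, each a translated product of $q$ differences. Each $\mathsf D$ comes with a set $I$ of $d'$ indices such that, for every $i\in I$, at least $p$ of its factors are differences along $E_i$.

Thus, for each $i\in I$, the vector $\mathsf D\theta(y)$ is a signed sum of $2^{q-p}$ differences of the kind considered in Step 1. Altogether these involve at most $C_1$ points $y+sw$. The vectors $w$ have norm at most $C_1A$ and depend on $Y$ and $v$, but not on $y$. Suppose that all these points lie in $Y\cap\bigcap_i\gamma_i^{-1}H$. Then \eqref{directional} bounds $\ell(\mathsf D\theta(y))$ for all $\ell\in F_i$ and $i\in I$. By Lemma \ref{kits}(c) for the $F_i$,
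\begin{equation}\label{full}
\|\Delta_{sv}^q\theta(y)\|\leq C_1A\rho^{2m}u^m.
\end{equation}

Let us estimate the measure of the set of $y\in V$ where \eqref{full} fails. As $s\to0$, the set of $y\in Y$ for which some $y+sw$ leaves $Y$ has measure tending to $0$, uniformly in $v$. So does the set of $y\notin X$ for which some $y+jsv$, $j\leq q$, lies in $X$. For the other $y\notin X$ the difference vanishes. The remaining exceptions have measure at most
\[\Big|X\setminus\bigcup Y\Big|+C_1\sum_i\sum_Y|Y\setminus\gamma_i^{-1}H|\leq C_1\delta,\]
since the $\gamma_i$ preserve the measure. Hence, for small $u_0$ and every $\|v\|\leq R$, inequality \eqref{full} holds outside a set of measure $C_1\delta$.

\smallskip

\emph{Step 3: a new flat set.} By Lemma \ref{diff}, there is a set $Z$ with $|Z|\leq C_1\delta$ such that, on each ball of radius $s$, the map $\theta$ is within $C_2\rho^{2m}u^m$ of a polynomial of degree $<q$ outside $Z$. Choose balls of radius $s$, centred in $X$ and with bounded overlap, whose concentric balls of radius $s/2$ cover $X$. Remove from $H\setminus Z$ every chosen ball in which $H\setminus Z$ has relative measure less than $\delta$. The remaining set $H'$ satisfies $|H'|\geq1-C_1\delta$. We now fix $\delta\leq\delta_0$ so small that this is at least $1-\delta_0$.

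Consider a ball of radius $\rho^3r=\rho^2s$ which meets $H'$. For $\rho\leq1/2$ it lies in a chosen ball $x_0+sB$ which was not removed. At the points $x_0+sa$ of $H\setminus Z$ with $a\in B$ we have
\[\|\theta(x_0+sa)-P(a)\|\leq C_2\rho^{2m}u^m,\qquad\|\theta(x_0+sa)-Q(\rho a)\|\leq u^m.\]
Here $P$ has degree $<q$, and $Q$ comes from the flatness of $H$ at $x_0$. By Remez' inequality, all derivatives of $P(a)-Q(\rho a)$ are bounded by $C_2u^m$ on $B$. So $\|D^iP\|\leq C_2u^i$ on $B$ for $1\leq i\leq m$.

Let $x_0+sa_0$ be the centre of the small ball. The Taylor polynomial of degree $m-1$ of $a\mapsto P(a_0+\rho^2a)$ has $i$-th derivative at $0$ bounded by $C_2(\rho^2u)^i$, and its error on $B$ is at most $C_2(\rho^2u)^m$. Hence $H'$ is $(\rho^3r,C_2\rho^2u)$-flat.

\smallskip

\emph{Step 4: recovering the lost measure.} Apply Lemma \ref{spread} to $H'$, with $\delta/2$ in place of $\delta$ and with $t$ such that $2^{-t}\leq\delta/2$. This is allowed if $u_0$ is small. We get a $(\rho^3r/C_2,C_2\rho^2u)$-flat set of measure at least $1-\delta$. Since $C_2$ does not depend on $n$, we can choose $n$ so that $C_2\rho\leq1$.
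\end{proof}

\textbf{One set for all scales.} Fix $m\geq2$ and $\eta>0$. By Lusin's theorem, $\theta$ is continuous on a compact set of measure $\geq1-\delta$. This set is $(r_0,u_0)$-flat for some $r_0\leq u_0$, with constant polynomials. Proposition \ref{step} then gives, for every $j$, a $(\rho^{4j}r_0,\rho^ju_0)$-flat set of measure $\geq1-\delta_0$.

Apply Lemma \ref{spread} to these sets, with a single set $K$ of measure $\geq1-\eta$ and with $t=t_j=\lceil2\log_2j\rceil$. Note that $C^{t_j}$ grows only polynomially in $j$. So for large $j$ the lemma applies, and $K$ becomes $(\rho^{5j},\rho^{j/2})$-flat after removal of a set of measure at most $j^{-2}$. Remove these sets for all $j\geq j_0$, with $j_0$ large. We obtain a set $K_m$ of measure $\geq1-2\eta$ with the following property. For every $x$ and every $r\leq1$ there is a polynomial $P_{x,r}$ of degree $<m$ such that
\begin{equation}\label{campanato}
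\|\theta-P_{x,r}\|\leq C_m\,r^{m/10}\qquad\text{on }K_m\cap(x+rB).
\end{equation}
Letting $\eta$ depend on $m$, we can make the measure of $K_\infty=\bigcap_mK_m$ as close to $1$ as we like.

\medskip

\textbf{Extension to a smooth map.} By the density theorem, there are a compact set $L\subset K_\infty$ of nearly the same measure and $r_2>0$ such that $K_\infty$ fills at least half of $x+rB$ for all $x\in L$ and $r\leq r_2$.

Fix an integer $l$ and take $m$ with $\sigma=m/10>l+1$. Let $x,y\in L$ and $r/2\leq r'\leq r\leq r_2$, and suppose that $y+r'B\subset x+rB$. By \eqref{campanato} and Remez' inequality,
\begin{equation}\label{compare}
D^i(P_{x,r}-P_{y,r'})=O(r^{\sigma-i})\qquad\text{on }x+rB.
\end{equation}
Take $y=x$ and sum over dyadic scales. We find that $D^{l+1}P_{x,r}$ is bounded on $x+rB$, uniformly in $x\in L$ and $r$. We also find that the limits $\theta_i(x)=\lim_{r\to0}D^iP_{x,r}(x)$ exist for $i\leq l$, with
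\[\theta_i(x)=D^iP_{x,r}(x)+O(r^{\sigma-i}).\]
The same comparison between two values of $m$ shows that $\theta_i$ does not depend on $m$. Clearly $\theta_0=\theta$ on $L$.

For nearby $x,y\in L$, use \eqref{compare} with $r=2\|x-y\|$ and $r'=r/2$, and expand $D^iP_{x,r}$ at $x$. This gives
\[\theta_i(y)=\sum_{j=0}^{l-i}\frac1{j!}\,\theta_{i+j}(x)(y-x)^j+O(\|x-y\|^{l+1-i})\qquad(i\leq l),\]
uniformly on $L$. As $l$ is arbitrary, Whitney's extension theorem \cite{Whi} provides a $C^\infty$ map $\Theta:V\to W$ which equals $\theta$ on $L$. Since $|L|$ is arbitrarily close to $1$, the map $\theta$ is piecewise smooth.

By Sard's theorem the critical values of $\Theta$ form a null set. Since $\theta$ preserves the measure class, $\Theta$ is a submersion at almost every point of $L$. In particular $d\geq d'$. If $d>d'$, Fubini's theorem would give a fibre of $\Theta$ meeting $L$ in more than one point, whereas $\theta$ is injective. So $d=d'$, and $\Theta$ is a local diffeomorphism at almost every point of $L$. The assertion on derivative cocycles follows from the chain rule at density points. \qed

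\section{Actions on quotients of semisimple groups}

\subsection{Maps with zero derivative}

A piecewise smooth map with zero derivative can have a non-atomic distribution, since its pieces may be Cantor sets. We first rule this out for compatible maps. Let $X$ and $\cR$ be as in Section 2, and let $\alpha(\gamma,x)=Df(x)$ be the derivative cocycle.

\begin{prop}\label{constant}
Let $\varphi:X\to W$ be compatible and piecewise smooth, with $D\varphi=0$ almost everywhere. Assume that $\cR$ is strongly ergodic and that the dual cocycle of $\alpha$ has no invariant field. Then $\varphi$ takes countably many values outside a null set.
\end{prop}

\begin{proof}
We use flatness of order $m=1$. We claim that there are $C'$ and $r_0$ with the following property: if $r\leq r_0$ and there is an $(r,u)$-flat set of measure $\geq1-\delta_0$, then there is a $(2r,C'u)$-flat set of measure $\geq1-\delta_0$.

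Let $\delta$ be small and let $R$ be given by Lemma \ref{diff} for $q=1$. Lemma \ref{spread} provides an $(r/C,Cu)$-flat set $H$ with $|H|\geq1-\delta$, where $C$ is independent of $r$ and $u$. Apply Lemma \ref{kits}, taking for $\beta$ the dual cocycle of $\alpha$. Then $F_1,\dots,F_d$ are subspaces of $V$, and we choose $n$ so that $\alpha(\gamma_i,y)$ has norm at most $1/(4ARC)$ on $F_i$. As before, we may assume that $\gamma_i$ has a single label $(f_i,h_i)$ on each $Y$.

For $\|v\|\leq R$ write $v=v_1+\dots+v_d$ with $v_i\in F_i$ and $\|v_i\|\leq AR$. For $y\in Y$ put $y_i=y+2r(v_1+\dots+v_i)$. Suppose that $y_{i-1}$ and $y_i$ lie in $Y\cap\gamma_i^{-1}H$. Their images under $f_i$ lie in $H$, at distance at most $r/(2C)+O(r^2)\leq r/C$. Hence
\[\|\varphi(y_i)-\varphi(y_{i-1})\|\leq2Cu\,\mathrm{Lip}(h_i^{-1}).\]
Extend $\varphi$ by $0$ and count exceptions as in Step 2 of Proposition \ref{step}. For small $r_0$, we get $\Delta_{2rv}\varphi=O(u)$ outside a set of measure $(2d+2)\delta$. If $\delta$ is small enough, Lemma \ref{diff} proves the claim.

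All derivatives of $\varphi$ of positive order vanish almost everywhere. So there is a compact set of measure $\geq1-\delta_0$ which, for every $l$, is $(r,C_lr^l)$-flat for all small $r$. Take $2^l>C'$, start from $r=2^{-j}r_0$, apply the claim $j$ times and let $j\to\infty$. We obtain $(r_0,u)$-flat sets of measure $\geq1-\delta_0$ for every $u>0$. Finitely many balls of radius $r_0$ cover $X$, so the distribution of $\varphi$ has an atom. By ergodicity and compatibility, it is purely atomic.
\end{proof}

\subsection{Equivariant maps}

Let $G,\Lambda,\Gamma$ be as in Theorem \ref{semisimple}. The action $\Gamma\act G/\Lambda$ is essentially free because the centre of $G$ is trivial. It is ergodic by the Howe--Moore theorem \cite{HM}, because $\Gamma$ is unbounded in every simple factor.

The stabilizer of a probability measure on a real projective space is an algebraic group, in which the pointwise stabilizer of the support is normal and cocompact \cite[Theorem 3.11]{Sha}. Since $\Gamma$ is Zariski dense and $G$ has no compact factor, this gives the following fact.

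\begin{quote}
$(*)$\quad In an algebraic representation of $G$, every $\Gamma$-invariant probability measure on the projective space is carried by $G$-fixed lines. Consequently, a measurable $\Gamma$-equivariant field of vectors or subspaces over $G/\Lambda$ is constant and $G$-invariant.
\end{quote}

We trivialize tangent bundles by right translations, so that $(\gamma,\lambda)$ has derivative $\Ad\gamma$. By $(*)$, there is no invariant probability measure on $\PP(\g)$ or on $\PP(\g^*)$. So the action is strongly ergodic by Lemma \ref{cotangent}, and both Theorem \ref{main} and Proposition \ref{constant} apply to it.

The commutant of $\ad\g$ in $\End(\g)$ is a product of copies of $\R$ and $\mathbb C$, one for each simple ideal. We denote it by $\mathfrak c$.

\begin{lem}\label{maurer}
Let $X$ be a subset of positive measure of a fundamental domain for $\Lambda$ in $G$, and let $\varphi:X\to G$ be piecewise smooth. Assume that there is a countable subgroup $D<G$ such that $\varphi(\gamma x\lambda^{-1})\in\gamma\varphi(x)D$ for almost all $x\in X$ and all $(\gamma,\lambda)\in\Gamma\times\Lambda$ with $\gamma x\lambda^{-1}\in X$. Then there is a projection $\pi$ of $G$ onto a product of simple factors such that $\pi(x)^{-1}\varphi(x)$ takes countably many values outside a null set.
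\end{lem}

\begin{proof}
The derivative $c(x)\in\End(\g)$ of $\varphi$ satisfies $c(\gamma x\lambda^{-1})=\Ad\gamma\circ c(x)\circ\Ad\gamma^{-1}$. It extends to an equivariant field over $G/\Lambda$, so by $(*)$ it is a constant $c\in\mathfrak c$.

Let $\omega$ be the right invariant Maurer--Cartan form. Then $\varphi^*\omega=c\circ\omega$ almost everywhere. Taking exterior derivatives at density points gives $[cv,cw]=c[v,w]$ for all $v,w\in\g$. Since $c\in\mathfrak c$ and $\g=[\g,\g]$, we get $c^2=c$. Thus $c$ is the derivative of a projection $\pi$ onto a product of simple factors. Let $\pi'$ be the complementary projection.

The map $\varphi_0(x)=\pi(x)^{-1}\varphi(x)$ has zero derivative and satisfies
\[\varphi_0(\gamma x\lambda^{-1})\in\pi(\lambda)\pi'(\gamma)\,\varphi_0(x)\,D.\]
After restriction to a smaller set and passage to charts, it is a compatible map. By Proposition \ref{constant} it takes countably many values on that set, hence on $X$ by ergodicity.
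\end{proof}

\subsection{Proof of Theorem \ref{semisimple}}

Put $\mathcal S=\Gamma\times\Lambda$ and $\mathcal S'=\Gamma'\times\Lambda'$. Using fundamental domains, we view $\theta$ as a bijection between subsets $X\subset G$ and $X'\subset G'$ which matches the orbit relations of $\mathcal S$ and $\mathcal S'$. When $x$ and $y=\gamma x\lambda^{-1}$ lie in $X$, we write $\theta(y)=\gamma'\theta(x)\lambda'^{-1}$.

\medskip

\textbf{The local form of $\theta$.} By Theorem \ref{main}, $\theta$ is a piecewise diffeomorphism. Its derivative $L(x):\g\to\g'$ is invertible and satisfies
\begin{equation}\label{intertwine}
L(y)=\Ad\gamma'\circ L(x)\circ\Ad\gamma^{-1}.
\end{equation}
The subspaces $L(x)(\ad\g)L(x)^{-1}$ form a $\Gamma'$-equivariant field over $X'$. By $(*)$ they are normalized by $G'$. In other words, the Lie algebra $\mathfrak h=L(x)^{-1}(\ad\g')L(x)$ normalizes $\ad\g$. The normalizer of $\ad\g$ in $\End(\g)$ is $\ad\g\oplus\mathfrak c$. As $\mathfrak c$ is abelian and $\mathfrak h=[\mathfrak h,\mathfrak h]$, we have $\mathfrak h\subset\ad\g$. Equality holds because the dimensions agree.

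Conjugation by $L(x)$ therefore defines an isomorphism $\iota(x):G\to G'$, which depends piecewise smoothly on $x$. By \eqref{intertwine} and ergodicity, its class modulo inner automorphisms is constant. We identify $G'$ with $G$ through a member of this class. Then $\iota(x)$ is conjugation by $\zeta(x)^{-1}$ for a piecewise smooth map $\zeta:X\to G$, and \eqref{intertwine} gives
\[\zeta(y)=\gamma\,\zeta(x)\,\gamma'^{-1},\qquad\zeta(y)\theta(y)=\gamma\,\zeta(x)\theta(x)\,\lambda'^{-1}.\]
By Lemma \ref{maurer}, there are projections $\pi_1,\pi_2$ and countably valued maps $a,b$ such that $\zeta(x)\theta(x)=\pi_1(x)b(x)$ and $\zeta(x)=\pi_2(x)a(x)$. Hence $\theta(x)=\Theta_x(x)$, where
\[\Theta_x(g)=a(x)^{-1}\,\pi_2(g)^{-1}\pi_1(g)\,b(x).\]
On a simple factor where $\pi_1$ and $\pi_2$ agree, the derivative of $\Theta_x$ would vanish. So $\pi_1$ and $\pi_2$ are complementary, and each $\Theta_x$ has the form required in the theorem.

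\medskip

\textbf{A single map suffices.} Two distinct analytic maps on $G$ agree only on a null set, and there are countably many maps $\Theta_x$. So for almost every $x\in X$, if $sx\in X$ and $\theta(sx)=s'\theta(x)$ with $s\in\mathcal S$ and $s'\in\mathcal S'$, then $\Theta_{sx}\circ s=s'\circ\Theta_x$. Consequently the coset $p(x)=\mathcal S'\Theta_x$ extends to a countably valued map $p$, defined almost everywhere on $G$, such that $p(sg)=p(g)s^{-1}$.

We show that $p$ is constant, by Mautner's argument. For $h\in G$ put
\[\ell(h)=\mu\{g\Lambda:p(hg)\neq p(g)\}.\]
The function $\ell$ is symmetric and subadditive, and it tends to $0$ at the identity. So it is continuous, and its zero set $G_0$ is a closed subgroup. Since $\ell$ is invariant under conjugation by $\Gamma$, the Lie algebra of $G_0$ is an ideal.

Let $\g_1$ be a simple ideal of $\g$. Choose $\gamma_n\in\Gamma$ such that the norm $t_n$ of $\Ad\gamma_n$ on $\g_1$ tends to infinity and $t_n^{-1}\Ad\gamma_n$ converges on $\g_1$ to some $P\neq0$. For $v\in\g_1$,
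\[\ell(\exp Pv)=\lim\ell\big(\gamma_n\exp(v/t_n)\gamma_n^{-1}\big)=\lim\ell(\exp(v/t_n))=0.\]
So the Lie algebra of $G_0$ meets $\g_1$ non-trivially, and hence contains it. Therefore $G_0=G$, and $p$ is almost everywhere equal to a single coset $\mathcal S'\Theta$, where $\Theta$ is one of the $\Theta_x$.

This gives $\theta(x)\in\mathcal S'\Theta(x)$, and the equivariance of $p$ gives $\Theta\mathcal S\Theta^{-1}\subset\mathcal S'$. Conversely, let $s'\in\mathcal S'$. Since $\theta^{-1}$ also preserves orbits, $\Theta^{-1}s'\Theta$ maps almost every point into its own $\mathcal S$-orbit. It therefore agrees with some $s\in\mathcal S$ on a set of positive measure, hence everywhere. So $\Theta\mathcal S\Theta^{-1}=\mathcal S'$.

\medskip

\textbf{The simple case.} If $G$ is simple, then $\Theta(g)=\tau(g)b$ or $\Theta(g)=\tau(g)^{-1}b$. The equality $\Theta\mathcal S\Theta^{-1}=\mathcal S'$ gives (a) in the first case and (b) in the second. Conversely, (a) or (b) provides such a map $\Theta$. It induces a stable orbit equivalence, because the two orbit relations are restrictions of the ergodic orbit relations of $\mathcal S$ and $\mathcal S'$. \qed

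\subsection{Proof of Corollary \ref{factors}}

Popa and Vaes \cite[Theorem 1.1]{PV} proved that $L^\infty(X)$ is the only Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$, up to unitary conjugacy, for every free ergodic probability measure preserving action of a non-amenable discrete subgroup $\Gamma$ of a rank one simple Lie group with finite centre. By \cite{FM}, our two factors are therefore stably isomorphic exactly when the actions are stably orbit equivalent, and with the same amplification constants. Theorem \ref{semisimple} now gives the classification.

When the two actions coincide, the map $\Theta$ preserves the Haar measure of $G$. So the fundamental group is trivial. Finally, let $G=G'=\mathrm{PSL}_2(\R)$ and $\Gamma=\Gamma'$. In both cases (a) and (b), some automorphism of $G$ carries $\Lambda$ onto $\Lambda'$, and every automorphism of $G$ is induced by an isometry of $\mathbb H^2$. \qed

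\begin{small}
\begin{thebibliography}{HMV}

\bibitem[Bou]{Bou} M. Bouljihad, \emph{Rigidity for group actions on homogeneous spaces by affine transformations}, arXiv:1502.04339.

\bibitem[Bru]{Bru} Yu. A. Brudnyi, \emph{A multidimensional analog of a theorem of Whitney}, Math. USSR-Sb. 11 (1970).

\bibitem[BG]{BG} Yu. A. Brudnyi and M. I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR-Izv. 7 (1973).

\bibitem[Bur]{Bur} M. Burger, \emph{Kazhdan constants for $\mathrm{SL}(3,\Z)$}, J. Reine Angew. Math. 413 (1991).

\bibitem[Cam]{Cam} S. Campanato, \emph{Propriet\`a di una famiglia di spazi funzionali}, Ann. Scuola Norm. Sup. Pisa 18 (1964).

\bibitem[DD]{DD} J. DeWitt and D. Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, preprint (2025).

\bibitem[FM]{FM} J. Feldman and C. C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras I, II}, Trans. Amer. Math. Soc. 234 (1977).

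\bibitem[Fur1]{Fur1} A. Furman, \emph{Orbit equivalence rigidity}, Ann. of Math. 150 (1999).

\bibitem[Fur2]{Fur2} A. Furman, \emph{Outer automorphism groups of some ergodic equivalence relations}, Comment. Math. Helv. 80 (2005).

\bibitem[FK]{FK} H. Furstenberg and Y. Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math. 46 (1983).

\bibitem[GP]{GP} D. Gaboriau and S. Popa, \emph{An uncountable family of nonorbit equivalent actions of $\mathbb F_n$}, J. Amer. Math. Soc. 18 (2005).

\bibitem[Ger]{Ger} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations 16 (1991).

\bibitem[GHS]{GHS} A. Gorodnik, T. Hitchman and R. Spatzier, \emph{Regularity of conjugacies of algebraic actions of Zariski dense groups}, J. Mod. Dyn. 2 (2008).

\bibitem[HMV]{HMV} C. Houdayer, A. Marrakchi and P. Verraedt, \emph{Strongly ergodic equivalence relations: spectral gap and type III invariants}, Ergodic Theory Dynam. Systems 39 (2019).

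\bibitem[HM]{HM} R. Howe and C. C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979).

\bibitem[Ioa]{Ioa} A. Ioana, \emph{Strong ergodicity, property (T), and orbit equivalence rigidity for translation actions}, J. Reine Angew. Math. 733 (2017).

\bibitem[IS]{IS} A. Ioana and Y. Shalom, \emph{Rigidity for equivalence relations on homogeneous spaces}, Groups Geom. Dyn. 7 (2013).

\bibitem[IV]{IV} A. Ioana and S. Vaes, \emph{Rigid actions need not be strongly ergodic}, arXiv:1006.4502.

\bibitem[Jou]{Jou} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[Led]{Led} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, in Lyapunov exponents, Lecture Notes in Math. 1186, Springer (1986).

\bibitem[OW]{OW} D. Ornstein and B. Weiss, \emph{Ergodic theory of amenable group actions I}, Bull. Amer. Math. Soc. 2 (1980).

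\bibitem[Pop]{Pop} S. Popa, \emph{On a class of type II$_1$ factors with Betti numbers invariants}, Ann. of Math. 163 (2006).

\bibitem[PV]{PV} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014).

\bibitem[RS]{RS} R. Rubinfeld and M. Sudan, \emph{Robust characterizations of polynomials with applications to program testing}, SIAM J. Comput. 25 (1996).

\bibitem[Sha]{Sha} Y. Shalom, \emph{Invariant measures for algebraic actions, Zariski dense subgroups and Kazhdan's property (T)}, Trans. Amer. Math. Soc. 351 (1999).

\bibitem[Whi]{Whi} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934).

\bibitem[Zim]{Zim} R. J. Zimmer, \emph{Strong rigidity for ergodic actions of semisimple Lie groups}, Ann. of Math. 112 (1980).

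\end{thebibliography}
\end{small}

\end{document}
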